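\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\Pbar}{\overline{\mathbb{P}}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\LP}{\mathcal{LP}}
\newcommand{\Sine}{\operatorname{Sine}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}
\title[Level statistics and spectral type]{From level statistics to spectral type for half-line Schr\"odinger operators}
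\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the local eigenvalue statistics of a half-line Schr\"odinger operator control its spectral type, for any potential that is bounded below. If a given operator has Poisson statistics, or $\Sine_\beta$ statistics with $\beta<2$, on a set of energies, then for almost every boundary condition its spectrum there is pure point. For $\beta\geq2$, $\Sine_\beta$ statistics force the dimension of the spectral measure to be at most $1-2/\beta$, with equality under a mild a priori growth condition.
\end{abstract}

\maketitle
\sloppy

\section{Introduction}

The local statistics of finite-volume eigenvalues are commonly used to diagnose the spectral type of a Schr\"odinger operator. Poisson statistics are read as a sign of localization, and strong level repulsion as a sign of continuous spectrum. Most rigorous results go in the opposite direction. Localization estimates lead to Poisson statistics for Anderson-type models \cite{gk,han,minami,molchanov}, and absolute continuity leads to equally spaced eigenvalues, known as clock behavior \cite{als,els}.

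Between these extremes, the evidence comes from one-dimensional models with independent or Markovian randomness \cite{bfs,ks,kn,kvv,nakano}. For a random potential decaying like $x^{-1/2}$, the statistics are given by the $\Sine_\beta$ process of random matrix theory, with $\beta$ depending on the energy. A separate computation \cite{kls,ku} shows that the spectrum is pure point where $\beta<2$ and singular continuous where $\beta>2$, and the local dimension found in \cite{kls} equals $1-2/\beta$. It is natural to ask whether this agreement belongs to the models or to the statistics. There are reasons for caution. Breuer and Weissman \cite{bw}, following \cite{brSine}, showed that clock behavior can coexist with singular continuous spectrum. Finite regular trees have Poisson statistics even when the infinite tree has absolutely continuous spectrum \cite{aw}.

This paper shows that on the half-line the agreement belongs to the statistics. We derive the transition at $\beta=2$ and the dimension $1-2/\beta$ from the limiting eigenvalue process, with no independence, ergodicity or decay assumed of the potential. In particular, Poisson statistics imply localization.

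The closest general results that we know of are the following. Eichinger, Luki\'c and Simanek \cite{els} proved equal spacing almost everywhere on the absolutely continuous spectrum. Poisson or $\Sine_\beta$ statistics therefore imply that the spectrum is singular, but this does not distinguish between different kinds of singular spectrum. Eichinger, Luki\'c and Woracek \cite{elw} deduced one-dimensionality of the measure from sine kernel asymptotics, with regularly varying scaling, of the Christoffel--Darboux kernel. Breuer and Seelig \cite{bs} bounded zero spacings from below in terms of the dimension of the measure.

We turn to the precise setting. Let
\[
H=-\frac{d^2}{dx^2}+V
\]
act on $L^2(\bbR^+)$ with a self-adjoint boundary condition at $0$, where $V$ is locally integrable and bounded below. Let $u(z,x)$ solve $-u''+Vu=zu$ with this boundary condition, $(u,u')(z,0)$ being a fixed real unit vector. The spectral measure $\mu$ is the measure for which $f\mapsto\int f(x)u(\cdot,x)\,dx$ is unitary onto $L^2(d\mu)$. Rotating the initial vector by $\theta\in[0,\pi)$ gives all boundary conditions at $0$. We write $H_\theta$ and $\mu_\theta$ for the resulting operators and measures.

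Let $H^L$ be the restriction of $H$ to $[0,L]$ with a Dirichlet condition at $L$, and let $\xi_1^L<\xi_2^L<\dots$ be its eigenvalues. For an energy $E$ and a density $\rho>0$, the rescaled eigenvalues form the configuration
\[
\Xi_L=\left\{2\pi\rho L\,(\xi_j^L-E)\right\}_{j\geq1}.
\]
For $\beta>0$, $\Sine_\beta$ denotes the bulk limit of the $\beta$-ensembles \cite{ks,vv1}, with intensity $1/2\pi$. The values $\beta=1,2,4$ give the GOE, GUE and GSE statistics. We write $\Sine_0$ for the Poisson process with the same intensity.

\begin{definition}\label{def:stat}
Let $V,E,\rho$ be deterministic or random, with $-\inf V$, $|E|$ and $|\log\rho|$ bounded above by nonrandom constants. Choose $L$ independently of them, with $\log L$ uniform on $[0,N]$, and denote the joint law by $\bbP_N$. We say that $H$ has \emph{$\Sine_\beta$ statistics at $E$} if, for some such $\rho$, the law of $\Xi_L$ under $\bbP_N$ converges to $\Sine_\beta$ as $N\to\infty$. Configurations carry the vague topology.
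\end{definition}

\begin{remark}
Averaging over $L$ only weakens the hypothesis, and the definition covers three situations. The first is the usual one, in which $V$ is random, $E$ is fixed, and $\Xi_L$ converges in distribution as $L\to\infty$. In the second, $V$ is fixed and $E$ is uniform in an interval, so that one looks at the empirical statistics of $H^L$. In the third, both $V$ and $E$ are fixed and only the length is sampled.
\end{remark}

Set
\[
d(0)=\infty,\qquad d(\beta)=2\sqrt{2/\beta}\quad(0<\beta\leq2),\qquad d(\beta)=1+2/\beta\quad(\beta\geq2).
\]
Note that $d(\beta)>2$ exactly when $\beta<2$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\beta\geq0$ and assume that $H$ has $\Sine_\beta$ statistics at $E$. Then, for every $s<d(\beta)$,
\[
\lim_{r\downarrow0}\bbP\big(\mu([E-r,E+r])\leq r^s\big)=1.
\]
In particular, if $V$ and $E$ are not random, then $\mu([E-r,E+r])\leq r^s$ for all small $r$.
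\end{theorem}

For $\beta>2$ there is a matching lower bound. The statistics do not see a set of lengths of logarithmic density zero, so we need to know that such a set does not affect the growth rate of the solution. Let $S_L(\xi)=\int_0^Lu(\xi,x)^2dx$.

\begin{definition}\label{def:temp}
$H$ is \emph{tempered at $E$} if $|V|$ is bounded by a nonrandom constant and $X_L=\log\big(S_{2L}(E)/S_L(E)\big)$ satisfies
\[
\lim_{\Lambda\to\infty}\limsup_{N\to\infty}\bbE_N\left[X_L;\,X_L>\Lambda\right]=0.
\]
\end{definition}

For example, it is enough that $V$ be bounded and $\sup_{L\geq1}\bbE X_L^p<\infty$ for some $p>1$. The size of these bounds plays no role.

\begin{theorem}\label{thm:exact}
Let $\beta>2$. If $H$ has $\Sine_\beta$ statistics at $E$ and is tempered at $E$, then
\[
\lim_{r\downarrow0}\frac{\log\mu([E-r,E+r])}{\log r}=\lim_{L\to\infty}\frac{\log S_L(E)}{\log L}=1+\frac2\beta
\]
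in probability. If $V$ and $E$ are not random, these are ordinary limits.
\end{theorem}

The theory of rank one perturbations turns these theorems into statements about the spectral type.

\begin{corollary}\label{cor:pp}
Let $V$ be nonrandom and let $I$ be a Borel set. Assume that at a.e.\ $E\in I$, $H$ has $\Sine_{\beta(E)}$ statistics with $0\leq\beta(E)<2$. Then, for a.e.\ $\theta$, the measure $\mu_\theta$ is pure point on $I$, and each eigenfunction $\psi$ of $H_\theta$ with eigenvalue $E\in I$ satisfies
\[
\int_x^\infty|\psi|^2=O(x^{2-s})\qquad\text{for every }s<d(\beta(E)).
\]
In the Poisson case this decay is faster than any power.
\end{corollary}

\begin{corollary}\label{cor:dim}
Let $V$ be random or not, and let $I$ be a bounded Borel set. Assume that at a.e.\ $E\in I$, $H$ has $\Sine_{\beta(E)}$ statistics, where $\beta(\cdot)\geq0$ is measurable.

{\rm(i)} Almost surely, for a.e.\ $\theta$ and $\mu_\theta$-a.e.\ $E\in I$,
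\begin{equation}\label{eq:dim}
\liminf_{r\downarrow0}\frac{\log\mu_\theta([E-r,E+r])}{\log r}\leq\left(1-\frac2{\beta(E)}\right)_+ .
\end{equation}
For constant $\beta$, the restriction of $\mu_\theta$ to $I$ is thus carried by a set of Hausdorff dimension at most $(1-2/\beta)_+$.

{\rm(ii)} Assume also that $\beta(E)>2$ and that $H$ is tempered at a.e.\ $E\in I$. Then the quotient in \eqref{eq:dim} converges to $1-2/\beta(E)$ in measure with respect to $d\mu_\theta(E)\,d\theta\,d\bbP$ on $I$, and almost everywhere if $V$ is not random. In particular, almost surely $\mu_\theta$ is purely singular continuous on $I$ for a.e.\ $\theta$.
\end{corollary}

Thus, on the half-line, GOE and GUE statistics are incompatible with spectral measures of positive dimension, apart from a null set of boundary conditions.

\begin{remark}
Part (i), and the convergence in measure in (ii), also hold when $\beta$ is constant and the hypotheses are made for one random energy, uniform in $I$ and independent of $V$. The proof is the same.
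\end{remark}

\begin{remark}
Pure point spectrum on an interval of the spectrum cannot hold for every $\theta$ \cite{drms,gordon}. Note also that Corollary \ref{cor:pp} concerns an individual operator. For a random potential it requires the almost sure, logarithmically averaged form of the limit theorem. By the strong law for weakly correlated variables, that form follows from convergence in distribution if the covariance of $F(\Xi_L)$ and $F(\Xi_{L'})$ decays like a power of $|\log(L/L')|$ for a countable convergence determining family of bounded continuous $F$. From convergence in distribution alone we obtain dimension zero, and we do not claim point spectrum.
\end{remark}

The difficulty is that the eigenvalues of one operator $H^L$ do not determine its spectral weights, and we know nothing about the joint law of the eigenvalues at two lengths. We therefore look for bounds on $\mu$ by averages of positive functions of a single spectrum. Let $\varphi$ be the characteristic function of $\Xi_L$. Following the eigenvalues as $L$ varies, we bound the ratio of the masses of two concentric intervals from below by an average of $\sum_\lambda\varphi(0)^2/\varphi'(\lambda)^2$. A second moment argument estimates this sum for the limiting process and gives Theorem \ref{thm:main}. Theorem \ref{thm:exact} rests on an identity (Lemma \ref{lem:flux}) that writes each spectral weight as the total flux of mass across one gap while the boundary condition at $L$ makes a full turn. The flux across a short gap of length $y$ is of order $y^{-3}$, and the gap density of $\Sine_\beta$ vanishes like $y^\beta$. This explains why the threshold is $\beta=2$.

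Section 2 contains the deterministic lemmas, and Section 3 the estimates on the limiting processes. The theorems are proved in Sections 4 and 5, and the corollaries in Section 6.

\section{Preliminaries}

A dot denotes $\partial/\partial z$. The functions $u(\cdot,L)$ and $u'(\cdot,L)$ are entire of order $1/2$. The Christoffel--Darboux kernel $S_L(z,w)=\int_0^Lu(z,x)u(w,x)\,dx$ satisfies
\begin{equation}\label{eq:CD}
\begin{split}
S_L(z,w)&=\frac{u(z,L)u'(w,L)-u(w,L)u'(z,L)}{z-w},\\
S_L(\xi)&=(\dot uu'-u\dot u')(\xi,L).
\end{split}
\end{equation}
The first lemma is the continuum form of the Chebyshev--Markov--Stieltjes inequalities, which goes back to Krein \cite{krein}. We include a short reduction to the classical case.

\begin{lemma}\label{lem:CMS}
{\rm(a)} For $j\leq k$, $\mu([\xi_j^L,\xi_k^L])\leq\sum_{i=j}^k1/S_L(\xi_i^L)$.

{\rm(b)} If each of $(a,\xi)$ and $(\xi,b)$ contains two eigenvalues of $H^L$, then $1/S_L(\xi)\leq\mu((a,b))$.
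\end{lemma}

\begin{proof}
Impose any boundary condition at $L$, and let $\xi_1<\xi_2<\dots$ be the eigenvalues. For large $n$ put $q_n(z)=\prod_{j>n}(1-z/\xi_j)$. By \eqref{eq:CD} and Hadamard's theorem, the functions $S_L(\cdot,\xi_j)$, $j\leq n$, span the space of products of $q_n$ with polynomials of degree less than $n$. By Parseval's identity they are orthogonal in $L^2(d\mu)$, with squared norms $S_L(\xi_j)$. Hence
\[
\int p\,q_n^2\,d\mu=\sum_{j\leq n}\frac{p(\xi_j)q_n(\xi_j)^2}{S_L(\xi_j)}\qquad(\deg p\leq2n-2).
\]
There are polynomials of degree at most $2n-2$ that majorize $\chi_{(-\infty,\xi_k]}$, respectively minorize $\chi_{(-\infty,\xi_k)}$, with equality at $\xi_1,\dots,\xi_n$ (see \cite{simonCD}). Insert them and let $n\to\infty$. Since $q_n\to1$ locally uniformly and the support of $\mu$ is bounded below,
\[
\sum_{j<k}\frac1{S_L(\xi_j)}\leq\mu((-\infty,\xi_k))\leq\mu((-\infty,\xi_k])\leq\sum_{j\leq k}\frac1{S_L(\xi_j)}.
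\]
This gives (a). For (b), choose the boundary condition for which $\xi$ is an eigenvalue, say $\xi_k$. By interlacing $\xi_{k\pm1}\in(a,b)$, and the last display gives $\mu((\xi_{k-1},\xi_{k+1}))\geq1/S_L(\xi_k)$.
\end{proof}

\begin{lemma}\label{lem:trace}
If $H^L$ has no eigenvalue in $(-2r,2r)$, then $\int_{[-r,r]}S_L\,d\mu\leq4/3$.
\end{lemma}

\begin{proof}
Let $P$ be the spectral projection of $H$ for $[-r,r]$, and let $\chi$ be restriction to $[0,L]$. The integral is the squared Hilbert--Schmidt norm of $\chi P$. The conditions $(H^jf)(L)=0$, $0\leq j<k$, define a subspace of codimension at most $k$ in the range of $P$. For $f$ in this subspace, $\chi f$ lies in the domain of $(H^L)^k$, and
\[
(2r)^k\|\chi f\|\leq\|(H^L)^k\chi f\|=\|\chi H^kf\|\leq r^k\|f\|.
\]
So the $(k+1)$st singular value of $\chi P$ is at most $2^{-k}$.
\end{proof}

Let $\LP$ be the Laguerre--P\'olya class of nonzero locally uniform limits of real polynomials with only real zeros. A \emph{gap} of $f\in\LP$ is an interval between consecutive zeros.

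\begin{lemma}\label{lem:concave}
If $x$ lies in a gap $(\lambda,\lambda')$ of $f\in\LP$, then
\[
|f(x)|\geq\tfrac12\dist(x,\{\lambda,\lambda'\})\min\big(|f'(\lambda)|,|f'(\lambda')|\big).
\]
\end{lemma}

\begin{proof}
The function $|f(x)|/\big((x-\lambda)(\lambda'-x)\big)$ is log-concave on the gap. It is therefore bounded below by the smaller of its two boundary values.
\end{proof}

Let $f\in\LP$ have at least one zero. For real $x$ with $f(x)\neq0$, define the \emph{flux}
\[
g(x;f)=\frac1{2\pi}\int_{\bbR}\frac{dy}{f(x+iy)^2}.
\]
For any zero $\lambda$ of $f$,
\begin{equation}\label{eq:mono}
|f(x+iy)|/|x+iy-\lambda|\quad\text{is nondecreasing in }|y|,
\end{equation}
so the integral converges. By Cauchy's theorem $g$ is constant on each gap, and it jumps by the residue of $f^{-2}$ at each zero. Moreover, $g\geq0$. Indeed, $y\mapsto f(x)^2/f(x+iy)^2$ is a limit of products of the positive definite functions $(1-iy/(\lambda-x))^{-1}$, and an integrable positive definite function has a nonnegative integral. We write $G_R(f)$ for the sum of the values of $g$ over all gaps with both endpoints in $(-R,R)$.

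For real entire functions $A,B$ put
\[
A^\eta=A\cos\eta+B\sin\eta,\qquad K=A'B-AB'.
\]
Call the pair $(A,B)$ \emph{admissible} if every $A^\eta$ belongs to $\LP$ and has a zero, and $K$ has no real zero. The basic example is $(u(\cdot,L),u'(\cdot,L))$, for which $K=S_L$.

\begin{lemma}\label{lem:flux}
Let $(A,B)$ be admissible. For every real $x$,
\begin{equation}\label{eq:flux}
\frac1{|K(x)|}=\int_0^\pi g(x;A^\eta)\,d\eta .
\end{equation}
Consequently,
\begin{equation}\label{eq:fluxup}
\int_0^\pi G_R(A^\eta)\,d\eta\leq\frac1\pi\int_{-R}^R\frac{dx}{A(x)^2+B(x)^2}.
\end{equation}
If $A$ has two zeros in each of $(R/2,R)$ and $(-R,-R/2)$, then also
\begin{equation}\label{eq:fluxlow}
\sum_{A(\lambda)=0,\ |\lambda|\leq R/2}\frac1{|K(\lambda)|}\leq\int_0^\pi G_R(A^\eta)\,d\eta .
\end{equation}
\end{lemma}

\begin{proof}
After shifting $\eta$ we may assume $A(x)=0$, so that $K(x)=A'(x)B(x)$. The zeros of $A^\eta$ are simple and move continuously, so each $A^\eta$ has a zero in a fixed bounded interval. By \eqref{eq:mono} and compactness, for each $\eps>0$ we have $|A^\eta(x+iy)|\geq c_\eps|y|$ for all $\eta$ and $|y|\geq\eps$. Since $(A^\eta)^{-2}=\partial_\eta\big(\sin\eta/(AA^\eta)\big)$, Fubini's theorem gives, for small $a>0$,
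\[
\int_a^{\pi-a}g(x;A^\eta)\,d\eta=\frac1{2\pi}\int_{\bbR}\frac{\sin2a\;dy}{(B^2\sin^2a-A^2\cos^2a)(x+iy)} .
\]
The denominator equals $A^aA^{\pi-a}$, so the region $|y|\geq\eps$ contributes $O(a)$. For $|y|<\eps$ the denominator is
\[
B(x)^2\sin^2a\,(1+O(y))+A'(x)^2y^2\cos^2a\,(1+O(y)).
\]
Fix a small $\eps$, substitute $y=at$ and let $a\to0$. By dominated convergence the right side tends to
\[
\frac1{\pi}\int_{\bbR}\frac{dt}{B(x)^2+A'(x)^2t^2}=\frac1{|K(x)|}.
\]
As $g\geq0$, this proves \eqref{eq:flux}.

The argument of $A+iB$ is strictly monotone on $\bbR$, with speed $|K|/(A^2+B^2)$. So the zeros of $A^\eta$ and $A^{\eta_0}$ interlace for distinct $\eta,\eta_0\in[0,\pi)$. Sum \eqref{eq:flux} over the zeros of $A^{\eta_0}$ in $(-R,R)$. The result is at least $\int G_R(A^\eta)\,d\eta$, and its average over $\eta_0$ is the right side of \eqref{eq:fluxup}. For \eqref{eq:fluxlow}, sum \eqref{eq:flux} over the zeros of $A$ in $[-R/2,R/2]$. For $0<\eta<\pi$ these lie in distinct gaps of $A^\eta$ with endpoints in $(-R,R)$.
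\end{proof}

\section{Estimates for the limiting processes}

Let $\Xi$ be the $\Sine_\beta$ process, $\beta\geq0$. It is simple and invariant under translations and reflection, and an interval of length $y$ is empty with probability $O(e^{-cy})$; see \cite{vv1} for $\beta>0$. From now on $R$ is a large parameter, and
\[
\delta=1/\log R,\qquad\Delta=\log^2R .
\]
In this section, \emph{with high probability} (w.h.p.) means with probability tending to $1$ as $R\to\infty$. Call a configuration \emph{regular} if it has no point in $[-4\delta,4\delta]$ and has at least two points in every open subinterval of $[-2R,2R]$ of length $\Delta$. Then $\Xi$ is regular w.h.p.

The product
\[
\zeta(z)=\lim_{Q\to\infty}\prod_{\lambda\in\Xi,\ |\lambda|<Q}\left(1-\frac z\lambda\right)
\]
converges locally uniformly, almost surely. For $\beta=0$ this holds because $\sum_{1<|\lambda|<Q}1/\lambda$ is an $L^2$-bounded martingale in $Q$. For $\beta>0$ it is part of the following theorem of Valk\'o and Vir\'ag, which we state after a linear change of time. Put $\gamma=2/\beta$ and $\sigma=\sqrt{2\gamma}$.

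\begin{theorem}[Theorem 1 of \cite{vv2}]\label{thm:VV}
Let $b_1,b_2$ be independent two-sided Brownian motions. The system
\begin{equation}\label{eq:SDE}
dA_t=\tfrac z2e^tB_t\,dt-\sigma B_t\,db_1,\qquad dB_t=-\tfrac z2e^tA_t\,dt+\sigma B_t\,db_2
\end{equation}
has a unique solution that is entire in $z$ and tends to $(1,0)$, uniformly for $|z|<1$, as $t\to-\infty$. If $\eta$ is independent of it and uniform on $[0,\pi)$, then $A_0+B_0\tan\eta$ has the law of $\zeta$.
\end{theorem}

We realize $\zeta$ in this way. By uniqueness, $(A_{t+s},B_{t+s})(e^{-s}z)$ has the same law as $(A_t,B_t)(z)$, so the convergence at $-\infty$ is locally uniform. Let $\Phi=A+iB$ and $\Phi^\#=A-iB$. The function $\Phi^\#$ is the de Branges structure function studied in \cite{vv2}. Thus $\Phi_t\neq0$ and $|\Phi^\#_t|\leq|\Phi_t|$ in the closed upper half-plane, the phase $\alpha_x(t)=-2\arg\Phi_t(x)$ increases with $x\in\bbR$, and $(A_0,B_0)$ is admissible. We normalize by $\alpha_0=0$. Then
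\begin{equation}\label{eq:zeros}
\Xi=\{x:\alpha_x(0)\in\pi-2\eta+2\pi\bbZ\}.
\end{equation}
With $W=b_2+ib_1$, It\^o's formula gives, for $\Im z\geq0$,
\begin{equation}\label{eq:logPhi}
d\log\Phi=-\tfrac{iz}2e^tdt+\tfrac\sigma2\big(1-\Phi^\#/\Phi\big)dW .
\end{equation}
For real $x$ this reads
\begin{equation}\label{eq:polar}
\begin{split}
d\log|\Phi(x)|^2&=\sigma\Re\big((1-e^{i\alpha_x})dW\big),\\
d\alpha_x&=xe^tdt-\sigma\Im\big((1-e^{i\alpha_x})dW\big).
\end{split}
\end{equation}
For $x<y$ the process $\alpha_y-\alpha_x$ is nonnegative and vanishes at $-\infty$. So \eqref{eq:polar} and Fatou's lemma give
\begin{equation}\label{eq:mean}
\bbE[\alpha_y(t)-\alpha_x(t)]\leq(y-x)e^t .
\end{equation}

The next estimate counts points where $|\zeta|$ is unusually small. We use the truncated second moment method of multiplicative chaos, in the form of \cite{berestycki}. Related results for the circular $\beta$-ensembles are in \cite{cn,ln}.

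\begin{proposition}\label{prop:lower}
Let $\beta\geq0$ and $s<d(\beta)$. With high probability,
\[
\sum_{\lambda\in\Xi\cap(0,R)}\zeta'(\lambda)^{-2}>R^s .
\]
If $\beta>0$, the sum may be restricted to $(R/4,R)$. The same holds for the reflected intervals.
\end{proposition}

\begin{proof}
The last claim follows by symmetry.

Suppose first that $\beta=0$. The function $f(t)=\log|1-1/t|$ lies in $L^2\cap L^3$ and has principal value integral $0$. So $\log|\zeta(x)|$ is the compensated Poisson integral of $f(\cdot/x)$. Fix $n$ and put $x_k=R^{1/2+k/(4n)}$ for $1\leq k\leq n$. The functions $x_k^{-1/2}f(\cdot/x_k)$ have a fixed $L^2$ norm, they are asymptotically orthogonal, and their $L^3$ norms tend to $0$. By the formula for the characteristic function of a Poisson integral, the variables $x_k^{-1/2}\log|\zeta(x_k)|$ converge to i.i.d.\ nondegenerate Gaussians. Hence, with limiting probability at least $1-c^n$ for a fixed $c<1$, some $k$ satisfies $|\zeta(x_k)|\leq\exp(-R^{1/4})$. W.h.p., $\Xi$ is regular and $\dist(x_k,\Xi)\geq\delta$ for all $k$. Apply Lemma \ref{lem:concave} and let $n\to\infty$.

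Now let $\beta>0$. Choose $q\in(0,1]$ with
\[
q^2\gamma<1,\qquad1+2q\gamma-q^2\gamma>s,
\]
which is possible since $s<d(\beta)$. Put $l=\log R$ and $\tau=l-l^{3/4}$. Let $x$ run over the integers in $[R/3,2R/3]$, and let $n$ be their number. For $t\in[-\tau,0]$ define
\[
Y_x(t)=\int_{-\tau}^t\Re(e^{i\alpha_x}dW),\qquad\cM_x(t)=\exp\big(q\sigma Y_x(t)-q^2\gamma(t+\tau)\big).
\]
Each $Y_x$ is a standard Brownian motion. Under the probability measure $\widetilde\bbP_x=\cM_x(0)\bbP$ it has drift $q\sigma$, while $\eta$ and the past before time $-\tau$ keep their laws. Let $\Omega_x$ be the event that
\[
\sup_{-\tau\leq t\leq0}|Y_x(t)-q\sigma(t+\tau)|\leq l^{2/3},\quad\log|\Phi_{-\tau}(x)|^2\leq l^{2/3},\quad\dist(x,\Xi)\geq\delta .
\]

\emph{Step 1: $\widetilde\bbP_x(\Omega_x)\to1$ uniformly in $x$.} The first condition is clear. The second follows from Chebyshev's inequality, since by \eqref{eq:polar} and \eqref{eq:mean}
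\[
\bbE\big(\log|\Phi_{-\tau}(x)|^2\big)^2\leq\sigma^2\int_{-\infty}^{-\tau}\min(4,2Re^t)\,dt\leq Cl .
\]
For the third, let $\omega=|\alpha_{x\pm\delta}-\alpha_x|$, with either sign. By \eqref{eq:zeros} and the independence of $\eta$, it suffices to show that $\omega(0)\to0$ in $\widetilde\bbP_x$-probability. By \eqref{eq:polar}, there is a $\widetilde\bbP_x$-Brownian motion $b$ such that
\[
d\omega=(\delta e^t+q\sigma^2\sin\omega)\,dt+2\sigma\sin(\omega/2)\,db
\]
on $[-\tau,0]$. As long as $\omega<2\pi$, the process $X=\tan(\omega/4)$ satisfies
\[
dX=\left(\delta e^t\frac{1+X^2}4+\sigma^2X\,\frac{q(1-X^2)+X^2}{1+X^2}\right)dt+\sigma X\,db .
\]
Since $\gamma(2q-1)\leq\gamma q^2<1$, we can fix $a\in(0,1)$ with $c:=\sigma^2(q+a^2-\frac12)<1$. While $X\leq a$, the drift is at most $\delta e^t+\sigma^2(q+a^2)X$. Put $\Gamma_t=e^{ct+\sigma b(t)}$. Then $d(X/\Gamma)\leq\delta e^t\,\Gamma^{-1}dt$, so until $X$ reaches $a$,
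\[
X_t\leq X_{-\tau}\frac{\Gamma_t}{\Gamma_{-\tau}}+\delta\int_{-\tau}^te^{v}\frac{\Gamma_t}{\Gamma_v}\,dv\leq\Gamma^*\left(e^\tau X_{-\tau}+\frac\delta{c'}\right).
\]
Here $c'=(1-c_+)/2$ and $\Gamma^*=\sup_{-\tau\leq v\leq t\leq0}e^{c'v+\sigma(b(t)-b(v))}$. The variable $\Gamma^*$ is tight, uniformly in $\tau$, because Brownian motion grows sublinearly. By \eqref{eq:mean}, $e^\tau\omega(-\tau)/\delta$ is also tight. So the right side tends to $0$ in probability, and Step 1 follows.

\emph{Step 2: if $t_0\in[-\tau,0]$ and $|x-y|e^{t_0}\geq1$, then}
\begin{equation}\label{eq:decor}
\bbE\big[\cM_x(0)\cM_y(0)\mid\mathcal F_{t_0}\big]\leq\exp\left(\frac{Ce^{-t_0}}{|x-y|}\right)\cM_x(t_0)\cM_y(t_0),
\end{equation}
where $\mathcal F_{t_0}$ is the past at time $t_0$. Put $\omega=\alpha_x-\alpha_y$ and $v=(x-y)e^t$. The drift of $\cM_x\cM_y$ is $q^2\sigma^2\cos\omega$ times $\cM_x\cM_y$. The process $\omega$ has drift $v$ and a bounded diffusion coefficient. Apply It\^o's formula to
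\[
\cM_x\cM_y\exp\big(-q^2\sigma^2v^{-1}\sin\omega\big).
\]
The two terms $\pm q^2\sigma^2\cos\omega$ cancel. For $|v|\geq1$, what remains of the drift is at most $C/|v|$ times the process. Since $\int_{t_0}^0dt/|v|\leq e^{-t_0}/|x-y|$, this gives \eqref{eq:decor}.

\emph{Step 3.} Let $\Sigma=\sum_x\cM_x(0)\chi_{\Omega_x}$. By Step 1, $\bbE\Sigma=n(1-o(1))$. By \eqref{eq:decor} with $t_0=-\tau$, the pairs with $|x-y|\geq le^\tau$ contribute at most $n^2(1+o(1))$ to $\bbE\Sigma^2$. For the other pairs take $t_0=-\min(\tau,\log_+|x-y|)$, and bound $\cM_x(t_0)$ by the first condition in $\Omega_x$. Using \eqref{eq:decor} when $x\neq y$, and $\bbE\cM_y(t_0)=1$, we get
\[
\bbE\big[\cM_x(0)\cM_y(0)\chi_{\Omega_x}\big]\leq C\exp\big(q^2\gamma(t_0+\tau)+q\sigma l^{2/3}\big).
\]
As $q^2\gamma<1$, these pairs contribute at most $Cnl\exp(\tau+q\sigma l^{2/3})=o(n^2)$. Hence $\Sigma/n\to1$ in probability.

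On $\Omega_x$ we have $\cM_x(0)\leq R^{q^2\gamma+o(1)}$. So w.h.p.\ at least $R^{1-q^2\gamma-o(1)}$ of the events $\Omega_x$ occur. Also, w.h.p.\ $|W(0)-W(-\tau)|\leq l^{2/3}$, $|\cos\eta|\geq\delta$ and $\Xi$ is regular. Then \eqref{eq:polar} shows that
\[
\zeta(x)^2\leq|\Phi_0(x)|^2/\cos^2\eta\leq R^{-2q\gamma+o(1)}
\]
whenever $\Omega_x$ occurs. By Lemma \ref{lem:concave}, an endpoint $\lambda\in(R/4,R)$ of the gap containing $x$ has $\zeta'(\lambda)^{-2}\geq R^{2q\gamma-o(1)}$. Each $\lambda$ arises from at most $2\Delta+2$ values of $x$, which completes the proof.
\end{proof}

\begin{proposition}\label{prop:upper}
Let $\beta>2$. For $R\geq1$,
\begin{equation}\label{eq:annealed}
\bbE\left[G_R(\zeta)\,|\zeta(iR)|^2\right]\leq CR^{1+\gamma}e^R .
\end{equation}
Moreover, for each $\eps>0$, w.h.p.\ $|\zeta(iR)|^2\geq R^{-\eps}e^R$.
\end{proposition}

\begin{proof}
The quantity $G_R(f)|f(iR)|^2$ does not change when $f$ is multiplied by a real constant, and $|A_0^\eta(iR)|\leq|\Phi_0(iR)|$. By \eqref{eq:fluxup}, the left side of \eqref{eq:annealed} is at most
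\[
\int_{-R}^R\bbE\left|\frac{\Phi_0(iR)}{\Phi_0(x)}\right|^2dx .
\]
By \eqref{eq:logPhi}, $\Phi_t(x+\cdot)/\Phi_t(x)$ satisfies the same equation and initial condition as $\Phi_t$, with $dW$ replaced by $e^{i\alpha_x}dW$. So it suffices to prove that
\begin{equation}\label{eq:second}
\bbE|\Phi_0(z)|^2\leq CR^\gamma e^R\qquad(\Im z=R,\ |\Re z|\leq R).
\end{equation}

We first treat times up to $-\log R$. Variation of constants in \eqref{eq:SDE} gives
\[
B_t=-\frac z2\int_{-\infty}^te^vA_v\,e^{\sigma(b_2(t)-b_2(v))-\gamma(t-v)}\,dv .
\]
The last factor is independent of the past at time $v$, and its $L^2$ norm is $e^{\gamma(t-v)}$. Let $\vartheta$ be the first time at which $|A_t|$ reaches $k\geq2$, and put $a(t)=\sup_{v\leq t}\|A_{v\wedge\vartheta}\|_2$. Since $\gamma<1$, Minkowski's inequality gives $\|B_t\chi_{\{t<\vartheta\}}\|_2\leq C|z|e^ta(t)$. The equation for $A$ then gives $a(t)\leq1+C|z|e^ta(t)$ for $|z|e^t\leq1$. So $a(t)\leq2$ as long as $|z|e^t$ is below a small constant. Let $k\to\infty$, and use Gronwall's inequality on the remaining time interval, whose length is bounded. We obtain $\bbE|\Phi_t(z)|^2\leq C$ at $t=-\log R$.

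For $t\geq-\log R$ put $y=Re^t$, $P=\bbE|\Phi_t(z)|^2$, $P^\#=\bbE|\Phi^\#_t(z)|^2$ and $\varrho=P^\#/P\leq1$. By \eqref{eq:SDE},
\[
\frac{dP}{dt}=yP+\gamma\,\bbE|\Phi-\Phi^\#|^2,\qquad\frac{dP^\#}{dt}=-yP^\#+\gamma\,\bbE|\Phi-\Phi^\#|^2,
\]
and $\bbE|\Phi-\Phi^\#|^2\leq(1+\sqrt\varrho)^2P$. It follows that $d\varrho/dt\leq-2y\varrho+4$. The function $4/y$ is a supersolution for $y\geq1$, so $\varrho\leq4/y$. Therefore
\[
\frac{d}{dt}\log P\leq y+\gamma+6y^{-1/2},
\]
and integration up to $t=0$ gives \eqref{eq:second}.

Finally, by \eqref{eq:logPhi}, $\log|\Phi_0(iR)|^2$ is the sum of $R-1$, of $\log|\Phi_{-\log R}(iR)|^2$, and of a martingale increment with variance at most $4\sigma^2\log R$. By scaling, the law of the second term does not depend on $R$. Also $|\zeta|\geq\frac12|\Phi_0|\,|1+e^{2i\eta}\Phi_0^\#/\Phi_0|$. At $iR$ the reciprocal of the last factor is tight, because $\eta$ is uniform and independent of $\Phi_0$. This proves the second claim.
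\end{proof}

\section{Proof of Theorem \ref{thm:main}}

We begin with some conventions, which remain in force in Section 5. For fixed $c>0$ and $x\geq0$, the laws of $L$ and $cL+x$ under $\bbP_N$ differ by $O(1/N)$ in total variation, locally uniformly in $c$ and $x$. So we may subtract $E$ from $V$ and rescale the half-line by the factor $2\pi\rho$. The boundary condition at $0$ may become random, which is harmless. Thus we assume that $E=0$ and $2\pi\rho=1$, and we write
\[
M(r)=\mu([-r,r]),\qquad\varphi_L(z)=u(z/L,L).
\]
The zero set of $\varphi_L$ is $\Xi_L$.

For an event $\mathcal A=\mathcal A(L)$ let $\Pbar(\mathcal A)=\limsup_N\bbP_N(\mathcal A)$. This does not change if $L$ is replaced by $cL$, and
\begin{equation}\label{eq:avg}
\Pbar(\mathcal A)=\limsup_{N\to\infty}\bbE_N\left[\frac1L\int_L^{2L}\chi_{\mathcal A(x)}\,dx\right].
\end{equation}
An event depending on $L$ and $R$ holds w.h.p.\ if $\Pbar$ of its complement tends to $0$ as $R\to\infty$. Regularity is an open condition, so $\Xi_L$ is regular w.h.p.

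Define
\[
Z_L=\min_{|y|\leq2\delta}\varphi_L(y)^2\sum_{\lambda\in\Xi_L,\ |\lambda|\leq R}\varphi_L'(\lambda)^{-2}.
\]
This depends only on $\Xi_L$. The following deterministic inequality connects it with $\mu$.

\begin{lemma}\label{lem:key}
Let $L\geq R$, and assume that $\Xi_L$ and $\Xi_{2L}$ are regular. Then
\[
M(\delta/L)\left(\frac1L\int_L^{2L}Z_x^{1/2}\,dx\right)^2\leq C\Delta\,M(2R/L),
\]
where $C$ depends only on the lower bound for $V$.
\end{lemma}

\begin{proof}
We may assume that $M(\delta/L)>0$. By Lemma \ref{lem:trace}, applied to $H^{2L}$, there is $\xi_*$ with $|\xi_*|\leq\delta/L$ and $S_{2L}(\xi_*)\leq\frac43M(\delta/L)^{-1}$. Since $|x\xi_*|\leq2\delta$ for $x\leq2L$,
\begin{equation}\label{eq:key1}
\int_L^{2L}\min_{|y|\leq2\delta}\varphi_x(y)^2\,dx\leq\int_L^{2L}u(\xi_*,x)^2\,dx\leq\frac4{3M(\delta/L)} .
\end{equation}

Next, differentiate $u(\xi_j^x,x)=0$ in $x$ and use \eqref{eq:CD}. This gives
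\[
\frac1{\dot u(\xi_j^x,x)^2}=-\frac1{S_x(\xi_j^x)}\frac{d\xi_j^x}{dx}.
\]
Let $J=[-R/L,R/L]$. By Sturm comparison, for $\xi\in J$ the function $u(\xi,\cdot)$ has at most $CL$ zeros in $[L,2L]$. In other words, at most $CL$ of the decreasing curves $x\mapsto\xi_j^x$ pass through $\xi$. Change variables along each curve, and use $S_x\geq S_L$ and $\varphi_x'(x\xi)=\dot u(\xi,x)/x$. We get
\[
\int_L^{2L}\sum_{\lambda\in\Xi_x,\ |\lambda|\leq R}\varphi_x'(\lambda)^{-2}\,dx\leq CL^3\int_J\frac{d\xi}{S_L(\xi)} .
\]
By Lemma \ref{lem:CMS}(b) and regularity, $1/S_L(\xi)\leq\mu([\xi-\Delta/L,\xi+\Delta/L])$ on $J$. So the right side is at most $CL^2\Delta M(2R/L)$. Combine this with \eqref{eq:key1} by the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $0<s<s'<d(\beta)$. The hypothesis says nothing about distant eigenvalues, and we handle them by convexity. For $Q\geq2R$ and $|z|<Q$, write
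\begin{equation}\label{eq:split}
\frac{\varphi_L(z)}{\varphi_L(0)}=p(z)e^{-h(z)},
\end{equation}
where, with $\lambda$ running over $\Xi_L$,
\[
p(z)=\prod_{|\lambda|<Q}\Big(1-\frac z\lambda\Big),\qquad h(z)=-\sum_{|\lambda|\geq Q}\log\Big(1-\frac z\lambda\Big).
\]
Note that $\varphi_L(0)\neq0$ for a.e.\ $L$, and that $h$ is convex on $(-Q,Q)$.

If $Q=Q(R)$ is large enough, Proposition \ref{prop:lower} shows that the polynomial $p$ formed from $\Sine_\beta$ satisfies w.h.p.
\begin{equation}\label{eq:p}
\min_{|y|\leq2\delta}p(y)^2>\frac12,\qquad\sum_{0<\pm\lambda<R}p'(\lambda)^{-2}>R^{s'}\quad\text{for both signs}.
\end{equation}
These conditions persist under small perturbations of a simple configuration with no point at $\pm Q$. So they hold w.h.p.\ for $\Xi_L$ as well. For each $|y|\leq2\delta$, convexity gives $h\geq h(y)$ on at least one side of $y$. Keeping only the zeros on that side, we see that \eqref{eq:p} implies $Z_L\geq R^{s'}/2$.

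By \eqref{eq:avg}, w.h.p.\ $Z_x\geq R^{s'}/2$ for at least half of all $x\in[L,2L]$. Lemma \ref{lem:key} now shows that w.h.p.
\begin{equation}\label{eq:gain}
M(2R/L)\geq c\,\Delta^{-1}R^{s'}M(\delta/L).
\end{equation}

It remains to add up these gains. If $M(\delta e^{-N})>0$, the monotonicity of $M$ gives
\begin{equation}\label{eq:tele}
\int_0^N\log\frac{M(2Re^{-t})}{M(\delta e^{-t})}\,dt\leq\log\frac{2R}\delta\cdot\log\frac{M(2R)}{M(\delta e^{-N})},
\end{equation}
and the integrand is nonnegative. Let $\eps>0$ satisfy $(1-\eps)^2s'>s$. Fix $R$ so large that \eqref{eq:gain} fails with $\Pbar<\eps^2$, and that $\log(c\Delta^{-1}R^{s'})\geq(1-\eps)s'\log(2R/\delta)$. For large $N$, with probability at least $1-\eps$, \eqref{eq:gain} holds for $L=e^t$ on a set of $t\in[0,N]$ of measure at least $(1-\eps)N$. On this event \eqref{eq:tele} gives
\[
M(\delta e^{-N})\leq M(2R)\,e^{-(1-\eps)^2s'N},
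\]
which is also true when the left side vanishes. Since $M(2R)$ is finite and $\eps$ is arbitrarily small, the theorem follows.
\end{proof}

\section{Proof of Theorem \ref{thm:exact}}

Throughout this section the hypotheses of Theorem \ref{thm:exact} hold, and we abbreviate $S_L=S_L(0)$. Tightness and convergence in law refer to $\bbP_N$ as $N\to\infty$. We first note that for every $\eps>0$,
\begin{equation}\label{eq:MS}
\lim_{r\downarrow0}\bbP\big(M(r)\geq1/S_{r^{-1-\eps}}\big)=1 .
\end{equation}
Indeed, apply Definition \ref{def:stat} with $e^N=r^{-1-\eps}$. With probability tending to $1$, there is $L\in[r^{-1-\eps/2},r^{-1-\eps}]$ for which $\Xi_L$ has two points in each of $(0,r^{-\eps/2})$ and $(-r^{-\eps/2},0)$. Lemma \ref{lem:CMS}(b) then gives $M(r)\geq1/S_L$.

The first lemma shows that the distant eigenvalues have no effect in the limit.

\begin{lemma}\label{lem:char}
$\varphi_L/\varphi_L(0)$ converges in law to $\zeta$, in the topology of locally uniform convergence.
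\end{lemma}

\begin{proof}
Temperedness gives $\bbE\log S_{e^N}=O(N)$. By \eqref{eq:MS}, $N^{-1}\log(1/M(e^{-N}))$ is bounded above in probability. Let $\eps>0$. By \eqref{eq:tele} and Markov's inequality, there is $\Lambda$ such that, for all large $R$,
\[
\Pbar\big(M(2R/L)\geq R^{\Lambda}M(\delta/L)\big)<\eps .
\]
Lemma \ref{lem:key} and \eqref{eq:avg} then give $\Pbar(Z_L>R^{\Lambda+1})<2\eps$ for large $R$.

Use \eqref{eq:split}, with $Q(R)$ large. We have $d(\beta)>1$, and $\Sine_\beta$ has $O(R)$ points in $[-R,R]$ on average. So Proposition \ref{prop:lower} shows that w.h.p.\ $p$ has zeros $\lambda_\pm$ with $R/4<\pm\lambda_\pm<R$ and $|p'(\lambda_\pm)|<1$. Let $h^*=\max h(\lambda_\pm)$. Since $h$ is convex and $h(0)=0$, we have $h^*\geq0$ and $h(y)\leq4|y|h^*/R$ for $|y|\leq R/4$. Together with the first part of \eqref{eq:p}, this gives $Z_L\geq\frac12e^{h^*}$.

Put $c_k=\sum_{|\lambda|\geq Q}\lambda^{-k}$. For $|y|\leq Q/2$ we have $h(y)\geq c_1y+c_2y^2/4$. Taking $y=\pm R/4$, we find that outside an event with $\Pbar<3\eps$,
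\[
\frac{|c_1|R}4+\frac{c_2R^2}{64}\leq h^*\leq(\Lambda+2)\log R .
\]
As $|h(z)|\leq|c_1||z|+c_2|z|^2$ for $|z|\leq Q/2$, the factor $e^{-h}$ is then close to $1$ on any given compact set once $R$ is large. For fixed $R$, the polynomial $p$ converges in law to the corresponding partial product of $\zeta$. Let $R\to\infty$ and then $\eps\to0$.
\end{proof}

Let $U(z,x)=(u(z,x),u'(z,x))^t$. Let $T_{x,y}(z)$ be the transfer matrix from $y$ to $x$, and put $T_{x,y}=T_{x,y}(0)$. Since $V$ is bounded, every solution $f$ at an energy $|z|\leq1$ satisfies
\begin{equation}\label{eq:sobolev}
\int_J|f'|^2\leq C\int_J|f|^2\qquad\text{on intervals }J\text{ of length at least }1.
\end{equation}

\begin{lemma}\label{lem:tight}
The following two random variables are tight:
\[
D_L=\sup_{0<y\leq L/4}\frac1y\int_{L-y}^{L+y}\|T_{x,L}\|^2\,dx,\qquad\frac{S_L}{L\,\|U(0,L)\|^2}.
\]
\end{lemma}

\begin{proof}
Consider a length $L_0\geq1$ such that $S_{4L_0}\leq\Lambda S_{L_0/2}$ and $\dist(0,\Xi_{4L_0})\geq1/\Lambda$. For large $\Lambda$ these conditions fail with small $\Pbar$. Let $w$ be the solution at energy $0$ that vanishes at $4L_0$ and has Wronskian $1$ with $u=u(0,\cdot)$. Let $J=[L_0/2,4L_0]$. The kernel of $(H^{4L_0})^{-1}$ is $\pm u(x)w(y)$ for $x<y$. Its restriction to $[0,L_0/2]\times J$ has rank one, so
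\[
S_{L_0/2}\int_Jw^2\leq\|(H^{4L_0})^{-1}\|^2\leq(4\Lambda L_0)^2 .
\]
Let $Y(x)$ be the fundamental matrix of the solutions $au$ and $w/a$, where $a^2=L_0/S_{L_0/2}$. Then $|\det Y|=1$, and \eqref{eq:sobolev} gives $\int_J\|Y\|^2\leq C\Lambda^2L_0$.

The Hardy--Littlewood maximal function of $\chi_J\|Y\|^2$ is at most $\Lambda'$ outside a set of measure $C\Lambda^2L_0/\Lambda'$. Let $L\in[L_0,2L_0]$ lie outside this set. Then $\|Y(L)^{-1}\|^2=\|Y(L)\|^2\leq\Lambda'$. Since $T_{x,L}=Y(x)Y(L)^{-1}$, we get $D_L\leq2\Lambda'^2$. Also $a^2\|U(0,L)\|^2\geq1/\Lambda'$, so $S_L\leq\Lambda\Lambda'L\|U(0,L)\|^2$. Take $\Lambda'$ much larger than $\Lambda^2$ and use \eqref{eq:avg}.
\end{proof}

Next we pass from varying the length to varying the boundary condition at $L$. In this section we put
\[
A_L(z)=\frac{u(z/L,L)}{\|U(0,L)\|},\qquad B_L(z)=\frac{u'(z/L,L)}{\|U(0,L)\|}.
\]

\begin{lemma}\label{lem:limit}
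The triple $(A_L,B_L,D_L)$ is tight. For every $\Lambda$ there is $C_\Lambda$ such that each limit in law $(A,B,D)$, along a sequence $N\to\infty$, has the following properties.

{\rm(a)} For every Borel function $F\geq0$ on the space of entire functions,
\[
\bbE\left[\chi_{\{D<\Lambda\}}\int_0^\pi F\big(A^\eta/A^\eta(0)\big)\,d\eta\right]\leq C_\Lambda\,\bbE F(\zeta).
\]

{\rm(b)} On $\{D<\Lambda\}$, $\max_\eta|A^\eta(iR)|\leq C_\Lambda\min_\eta|A^\eta(iR)|$ for all $R\geq4$.

{\rm(c)} Almost surely $(A,B)$ is admissible, and $A/A(0)$ has the law of $\zeta$.
\end{lemma}

\begin{proof}
Since $|A_L(0)|\leq1$, Lemma \ref{lem:char} shows that $A_L$ is tight. In the same way $u(z/L,L+x_0)/\|U(0,L)\|$ is tight for fixed $x_0$. If $x_0>0$ is small, the upper right entry of $T_{L+x_0,L}(z/L)$ is bounded away from $0$. Solving for $B_L$ shows that it is tight too.

(a) Write the first row of $T_{L+x,L}$ as $r(x)(\cos\eta(x),\sin\eta(x))$, with $\eta(0)=0$. Constancy of the Wronskian gives $\eta'=r^{-2}$. Let $\ell=\pi\Lambda$. If $D_L<\Lambda$ and $L\geq4\ell$, then
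\[
\eta(\ell)\geq\ell^2\Big/\int_0^\ell r^2\geq\pi .
\]
On $[0,\ell]$, both $r$ and $1/r$ are bounded in terms of $\Lambda$ and $\sup|V|$. By tightness,
\[
\frac{\varphi_{L+x}(z)}{\|U(0,L)\|}-r(x)A_L^{\eta(x)}(z)\longrightarrow0
\]
in probability, uniformly for $x\in[0,\ell]$ and bounded $z$. This difference vanishes at $z=0$. Also $(A_L(0),B_L(0))$ is a unit vector, so $|A_L^{\eta(x)}(0)|\geq\eps$ outside a set of $x\in[0,\ell]$ of measure $O(\eps)$. Therefore, if $F\geq0$ is bounded and Lipschitz,
\begin{multline*}
\bbE_N\left[\chi_{\{D_L<\Lambda\}}\int_0^\pi F\big(A_L^\eta/A_L^\eta(0)\big)\,d\eta\right]\\
\leq C_\Lambda\int_0^\ell\bbE_NF\big(\varphi_{L+x}/\varphi_{L+x}(0)\big)\,dx+o(1).
\end{multline*}
The expression in brackets is a lower semicontinuous function of $(A_L,B_L,D_L)$. So Lemma \ref{lem:char} gives (a) for such $F$. This is an inequality between two finite measures, and it extends to Borel $F$.

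(b) Let $z=iR/L$, with $L\geq R$ and $D_L<\Lambda$, and let $J=[L-L/R,L]$. The vector $v(x)=T_{x,L}^{-1}U(z,x)$ satisfies $\|v'\|\leq|z|\,\|T_{x,L}\|^2\|v\|$. By Gronwall's inequality,
\[
\|U(z,x)\|\geq e^{-\Lambda}\|U(z,L)\|/\|T_{x,L}\|\qquad(x\in J).
\]
By Jensen's inequality, the mean of $\|T_{x,L}\|^{-2}$ over $J$ is at least $1/\Lambda$. So \eqref{eq:CD} and \eqref{eq:sobolev} give
\[
\big|\Im(u'\bar u)(z,L)\big|=\frac RL\int_0^L|u(z,x)|^2dx\geq c\,\Lambda^{-1}e^{-2\Lambda}\|U(z,L)\|^2 .
\]
The left side is invariant under real rotations of $U$. Hence it is at most $|u\cos\eta+u'\sin\eta|\,\|U\|$, evaluated at $(z,L)$, for every $\eta$. This proves (b) for $(A_L,B_L)$, and the inequality passes to the limit.

(c) Each $A^\eta$ is either zero or in $\LP$, and some $A^\eta(0)$ equals $1$. By (b), no $A^\eta$ vanishes at $iR$, so all of them are in $\LP$. Since $A\not\equiv0$ and $A_L/A_L(0)$ is tight, $A(0)\neq0$ and $A/A(0)$ has the law of $\zeta$. In particular, $A$ has simple zeros, infinitely many in each direction. Interlacing persists in the limit, so every $A^\eta$ has a zero in the closure of each gap of $A$.

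The function $-B/A$ is a limit of Herglotz functions, and it is not a real constant. It therefore has simple poles and a nonvanishing derivative on $\bbR$. So $K$ can vanish on $\bbR$ only at a common zero $x$ of $A$ and $B$. Suppose there is one, and write $A^\eta(z)=(z-x)\widetilde A^\eta(z)$. Choose $\eta_0$ with $\widetilde A^{\eta_0}(x)=0$. The same property of $-B/A$ gives $(\widetilde A^{\eta_0})'(x)\neq0$. The residue of $(A^\eta)^{-2}$ at $x$ is $-2(\widetilde A^\eta)'(x)/\widetilde A^\eta(x)^3$, and it is the difference of two nonnegative fluxes. So, for large $R$ and $\eta$ near $\eta_0$,
\[
G_R(A^\eta)\geq c|\eta-\eta_0|^{-3}.
\]
But (a), (b) and \eqref{eq:annealed} show that almost surely $\int_0^\pi G_R(A^\eta)\,d\eta<\infty$ for all integers $R\geq4$. So almost surely there is no common zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
Fix $\eps>0$, and let $(A,B,D)$ be as in Lemma \ref{lem:limit}. By parts (a) and (b) of that lemma and \eqref{eq:annealed},
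\[
\bbE\left[\chi_{\{D<\Lambda\}}\max_\eta|A^\eta(iR)|^2\int_0^\pi G_R(A^\eta)\,d\eta\right]\leq C'_\Lambda R^{1+\gamma}e^R .
\]
We have $|A^\eta(0)|\geq1/2$ on a set of $\eta$ of measure $2\pi/3$. So part (a) also gives
\[
\bbP\Big(D<\Lambda,\ \max_\eta|A^\eta(iR)|^2<\tfrac14R^{-\eps}e^R\Big)\leq C_\Lambda\,\bbP\big(|\zeta(iR)|^2<R^{-\eps}e^R\big),
\]
which tends to $0$ by Proposition \ref{prop:upper}. Now use Markov's inequality, part (c) and \eqref{eq:fluxlow}. With probability tending to $1$ as $R\to\infty$,
\[
\sum_{A(\lambda)=0,\ |\lambda|\leq R/2}\frac1{|K(\lambda)|}<R^{1+\gamma+3\eps}.
\]
This convergence is uniform over all limits $(A,B,D)$, because $D_L$ is tight. The sum is a continuous function of the pair at almost every $(A,B)$. So the same bound holds w.h.p.\ for $(A_L,B_L)$. For that pair, \eqref{eq:CD} gives $K(\lambda)=S_L(\lambda/L)/(L\|U(0,L)\|^2)$. By Lemma \ref{lem:tight}, w.h.p.
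\[
\sum_{\lambda\in\Xi_L,\ |\lambda|\leq R/2}\frac1{S_L(\lambda/L)}\leq\frac{R^{1+\gamma+4\eps}}{S_L}.
\]

Let $w=\log(R/4\Delta)$ and $L'=e^{-w}L$. W.h.p.\ both $\Xi_L$ and $\Xi_{L'}$ are regular. Then Lemma \ref{lem:CMS}(a) shows that the last sum is at least $M(R/4L)=M(\Delta/L')$, and Lemma \ref{lem:CMS}(b) shows that this is at least $1/S_{L'}$. Thus w.h.p.
\begin{equation}\label{eq:rate}
\frac1w\log\frac{S_L}{S_{L'}}\leq1+\gamma+5\eps .
\end{equation}

The left side of \eqref{eq:rate} is always at most $w^{-1}\sum_{1\leq j\leq2w}X_{2^{-j}L}$. Let $\mathcal B$ be the event that \eqref{eq:rate} fails. As $N\to\infty$, the upper limit of the expectation of the left side over $\mathcal B$ is at most
\[
2\Lambda\,\Pbar(\mathcal B)+2\limsup_{N\to\infty}\bbE_N[X_L;\,X_L>\Lambda].
\]
By temperedness, this is arbitrarily small if we choose first $\Lambda$ and then $R$ large. On the other hand, the integral of the left side of \eqref{eq:rate} over $\log L\in[0,N]$ is at least $\log(S_{e^{N-w}}/S_1)$. It follows that
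\[
\lim_{L\to\infty}\bbP\big(S_L\leq L^{1+\gamma+6\eps}\big)=1 .
\]
With \eqref{eq:MS}, this gives the required lower bound on $M(r)$. The upper bound on $M(r)$ is Theorem \ref{thm:main}, and by \eqref{eq:MS} it implies the lower bound on $S_L$.
\end{proof}

\section{Proof of Corollaries \ref{cor:pp} and \ref{cor:dim}}

The arguments in this section follow Simon and Wolff \cite{sw} and del Rio, Jitomirskaya, Last and Simon \cite{drjls}. We use the following standard facts (see \cite{simonTI}). The Weyl function $m_\theta$ of $H_\theta$ is a Herglotz function with measure $\mu_\theta$ and no linear term. With $m=m_0$ and a suitable orientation of $\theta$,
\begin{equation}\label{eq:mtheta}
m_\theta=\frac{m\cos\theta+\sin\theta}{\cos\theta-m\sin\theta},\qquad\Im m_\theta=\frac{\Im m}{|\cos\theta-m\sin\theta|^2}.
\end{equation}
The average $\int_0^\pi\mu_\theta\,d\theta$ is Lebesgue measure, so a given Lebesgue null set is $\mu_\theta$-null for a.e.\ $\theta$. Finally, on the set where $m(E+i0)$ exists and is real, $\mu_\theta$ is carried by the energies with $m(E+i0)=\cot\theta$.

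\begin{proof}[Proof of Corollary \ref{cor:pp}]
By Theorem \ref{thm:main}, for a.e.\ $E\in I$ and all $2<s<d(\beta(E))$ we have $\mu([E-r,E+r])=O(r^s)$. Fix such an $E$. Then $(\xi-E)^{-1}\in L^2(d\mu)$, and $m(E+i0)$ exists and is real. The Weyl solution $\psi_z$ has transform $(\xi-z)^{-1}$. So as $r\downarrow0$, $\psi_{E+ir}$ converges in $L^2$ to a nonzero solution $\psi_E$. It satisfies the boundary condition $\theta$ exactly when $m(E+i0)=\cot\theta$. By the facts above, $\mu_\theta$ is pure point on $I$ for a.e.\ $\theta$, and its eigenfunctions there are multiples of such $\psi_E$.

For the decay, take an integer $n>s$. The transform of $\psi_E+\sum_{j=1}^n(-1)^j\binom nj\psi_{E+ijr}$ is
\[
\frac1{\xi-E}\prod_{j=1}^n\frac{-ijr}{\xi-E-ijr},
\]
whose squared norm in $L^2(d\mu)$ is $O(r^{s-2})$. By the Combes--Thomas estimate, $\int_x^\infty|\psi_{E+ijr}|^2\leq Cr^{-C}e^{-crx}$. Take $r=x^{-1+\eps}$. Then $\int_x^\infty|\psi_E|^2=O(x^{(1-\eps)(2-s)})$, and $\eps$ and $s$ are arbitrary.
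\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dim}]
Let $\Pi$ be the measure $\chi_I(E)\,d\mu_\theta(E)\,d\theta\,d\bbP$. Its marginal in $(E,V)$ is $\chi_I\,dE\,d\bbP$.

(i) Fix $d\in(1,2]$, and replace $I$ by its subset on which $d(\beta(E))\geq d$. We claim that for every $s>2-d$,
\begin{equation}\label{eq:Pi}
\lim_{r\downarrow0}\Pi\big(\mu_\theta([E-r,E+r])\leq r^s\big)=0 .
\end{equation}
Let $\eps>0$ be small, with $3\eps<s+d-2$. Apply Theorem \ref{thm:main} at finitely many powers of $r$ and use monotonicity. Outside a set of $(E,V)$ whose measure tends to $0$, we get $\mu([E-t,E+t])\leq t^{d-\eps}$ for all $t\in[r,r^\eps]$. The region $|\xi-E|>r^\eps$ contributes $O(r^{1-2\eps})$ to $\Im m(E+ir)$. Hence, again outside a set of vanishing measure,
\begin{equation}\label{eq:Imm}
\Im m(E+ir)\leq r^{d-1-3\eps}.
\end{equation}

Cover $I$ by $O(1/r)$ disjoint intervals $J$ of length $r$. Those that contain no energy satisfying \eqref{eq:Imm} have total $\Pi$-measure $o(1)$. For each of the others pick such an energy $E_J$, and define $\theta_J$ by $\cot\theta_J=\Re m(E_J+ir)$. By \eqref{eq:mtheta},
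\[
\mu_\theta(J)\leq2r\Im m_\theta(E_J+ir)\leq\frac{2r^{d-3\eps}}{\sin^2(\theta-\theta_J)} .
\]
The contribution of $J$ to \eqref{eq:Pi} is therefore at most
\[
\int_0^\pi\min\big(\mu_\theta(J),r^s\big)\,d\theta\leq Cr^{(s+d-3\eps)/2}=o(r).
\]
This proves \eqref{eq:Pi}. Passing to a subsequence in $r$, we see that the left side of \eqref{eq:dim} is at most $s$, $\Pi$-almost everywhere. Let $d$ and $s$ run over the rationals to obtain \eqref{eq:dim}. The statement about Hausdorff dimension follows by the usual covering argument.

(ii) Now write $d=1+2/\beta(E)\in(1,2)$. The quantity $(1+|m_\theta|^2)/\Im m_\theta$ does not depend on $\theta$, and it dominates $\Im m_\theta$. Hence
\begin{equation}\label{eq:dual}
\mu_\theta([E-r,E+r])\leq\frac{4r^2\,(1+|m(E+ir)|^2)}{\mu([E-r,E+r])}.
\end{equation}
For a.e.\ $E$, $m(E+ir)$ is bounded as $r\downarrow0$. By Theorem \ref{thm:exact}, the right side is $r^{2-d+o(1)}$ in $\Pi$-measure. Together with \eqref{eq:Pi}, this gives convergence in measure to $2-d=1-2/\beta(E)$. The limit lies strictly between $0$ and $1$, which excludes both atoms and an absolutely continuous part.

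Finally, let $V$ be nonrandom. For a.e.\ $E\in I$ we have $\mu([E-r,E+r])=r^{d+o(1)}$, and \eqref{eq:dual} gives $\mu_\theta([E-r,E+r])\leq r^{2-d+o(1)}$. For such $E$ the limit $m(E+i0)$ is real, and
\[
\frac{\mu([E-r,E+r])}{2r}\leq\Im m(E+ir)\leq|m(E+ir)-m(E+i0)|\leq r^{d-1+o(1)} .
\]
For $\Pi$-a.e.\ $(\theta,E)$ we also have $m(E+i0)=\cot\theta$, so \eqref{eq:mtheta} gives $\Im m_\theta(E+ir)=r^{1-d+o(1)}$. Let $t=r^{1+\eps}$. By the upper bound on $\mu_\theta$, the region $|\xi-E|>r$ contributes at most $tr^{-d+o(1)}$ to $\Im m_\theta(E+it)=t^{1-d+o(1)}$, which is negligible. The rest is at most $\mu_\theta([E-r,E+r])/t$. Hence $\mu_\theta([E-r,E+r])\geq t^{2-d+o(1)}$, and letting $\eps\to0$ finishes the proof.
\end{proof}

\end{document}
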